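\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\RM}{\mathsf{RM}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\rej}{rej}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

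\title{Shrinking the short code graph:\\
small set expanders with $2^{(\log n)^{1-o(1)}}$ large eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arora, Barak and Steurer asked how many eigenvalues close to $1$ a small set
expander can have. The \emph{short code} graph of Barak, Gopalan, H{\aa}stad,
Meka, Raghavendra and Steurer has $n$ vertices and $2^{(\log n)^{\delta}}$
eigenvalues above $1-\e$, where $\delta\approx 1/\log(1/\e)$. We raise this
exponent to $1-o(1)$ for every fixed $\e$. Specifically, we construct:
\begin{enumerate}
\item For all $\e,\eta>0$, explicit graphs of polylogarithmic degree with
$2^{(\log n)^{1-o(1)}}$ eigenvalues at least $1-\e$, in which all sets below
some constant volume have expansion at least $1-\eta$.
\item For all $\e>0$, graphs with $2^{(\log n)^{1-o(1)}}$ such eigenvalues in
which all sets of $o(n)$ vertices have expansion $1-o(1)$.
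\end{enumerate}
The exponent is optimal up to the $o(1)$ term. The main ingredient is a
subcode of the Reed--Solomon code, of nearly linear dimension, that keeps
large distance under products of arbitrary Frobenius twists of its codewords.
\end{abstract}

\tableofcontents

\section{Introduction}

A regular graph is a \emph{small set expander} if, for every set containing a
small enough fraction of the vertices, most of the edges at that set leave it.
Recognizing such graphs is closely tied to Khot's Unique Games
Conjecture~\cite{Khot02,RS10}. The subexponential algorithms of Arora, Barak
and Steurer~\cite{ABS10} for both problems rest on a spectral fact: an
$n$-vertex small set expander has at most $n^{O(\e)}$ eigenvalues above
$1-\e$. One can therefore afford to search through the span of the
corresponding eigenvectors~\cite{Kolla10}, in time exponential in its
dimension.

Arora et al.\ asked how large this dimension can really be. An upper bound far
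below theirs would give a much faster algorithm for small set expansion, and
a graph with many large eigenvalues is an obstacle to any such bound. (A proof
of the Unique Games Conjecture was recently announced~\cite{OpenAI26}. Its
statement does not concern expansion, and we make no use of it.)

The noisy hypercube is a small set expander with $(\log n)^{O(1)}$ large
eigenvalues. Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and
Steurer~\cite{BGHMRS} did much better with the \emph{short code graph}, a
Cayley graph on the polynomials of degree at most $d$ over $\F_2$. To obtain
eigenvalues $1-\e$ together with expansion $1-\eta$ they take
$d=\log(1/\e)+\log\log(1/\eta)+O(1)$, and the number of large eigenvalues is
then about
\begin{equation}\label{eq:old}
2^{(\log n)^{1/d}}
\end{equation}
\cite[Theorem 4.14]{BGHMRS}. The exponent $1/d$ tends to zero with $\e$. In
this paper we show that this decay is unnecessary.

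\subsection{Our results}

We write $\mu(S)$ for the fraction of vertices that lie in $S$, and $\Phi(S)$
for the fraction of edges at $S$ that leave it. Logarithms are in base two.

\paragraph{Small set expanders with more large eigenvalues.}
Our main theorem keeps the expansion guarantee of the short code graph, up to
constants, and replaces the exponent $1/d$ in~\eqref{eq:old} by $1-o(1)$.

\begin{itheorem}\label{ithm:main}
For all $\e,\eta\in(0,1/2)$ there are an integer
$d=\log(1/\e)+\log\log(1/\eta)+O(1)$, a constant $\mu_0=\eta^{O(1/\e)}$, and an
explicit infinite family of regular graphs such that the following holds.
An $n$-vertex graph in the family has degree $(\log n)^{O_d(1)}$, every set $S$
with $\mu(S)\le\mu_0$ has $\Phi(S)\ge 1-\eta$, and the number $N$ of eigenvalues
that are at least $1-\e$ satisfies
\[
\log N\;\ge\;\frac{\log n}{2^{\,8d^2(\log\log n)^{1-1/d}}}
\;=\;(\log n)^{1-o(1)} .
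\]
\end{itheorem}

Since $N\le n$, the exponent $1$ cannot be exceeded. In particular, no bound
of the form $2^{(\log n)^{0.99}}$ holds for the number of eigenvalues above
$1-\e$ in a small set expander, however small the constant $\e$ is.

\paragraph{Near-perfect expansion.}
By letting $d$ grow slowly we can have the expansion tend to $1$, as it does
in the noisy hypercube.

\begin{itheorem}\label{ithm:perfect}
For every $\e\in(0,1)$ there is an infinite family of regular graphs with
$2^{(\log n)^{1-o(1)}}$ eigenvalues at least $1-\e$, in which every set of $o(n)$
vertices has expansion $1-o(1)$.
\end{itheorem}

In both theorems the expansion comes from a bound on the $2\to4$ norm of the
top eigenspace. Theorem~\ref{ithm:main} also strengthens the separation
between list decoding from errors and from erasures that was noted
in~\cite{BGHMRS}; see Corollary~\ref{cor:codes}.

\paragraph{Comparison with earlier work.}
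As far as we know, the exponent $\Theta(1/d)$ of~\eqref{eq:old} had not been
improved. Barak et al.\ derive their graph from a locally testable code of
constant distance and very high rate, and this connection was developed
further by Gopalan, Vadhan and Zhou~\cite{GVZ14}. Lifted codes~\cite{GKS13,HRS15}
have slightly smaller redundancy than Reed--Muller codes in this regime.
Guruswami, Sudan, Velingker and Wang~\cite{GSVW15} showed that they are
essentially optimal among testable affine-invariant codes that contain the
relevant Reed--Muller code. Our construction does not impose affine invariance.
The clique products of Carmon and Yehudayoff~\cite{CY23} have polynomially many
large eigenvalues, but they contain sets of about $\sqrt n$ vertices with
expansion $o(1)$, so they are not small set expanders in the present sense.

\begin{remark}
We do not obtain $n^{\delta}$ large eigenvalues for a constant $\delta>0$, and
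that question remains open. We also do not prove a ``Majority is Stablest''
theorem for our graph, and so we make no claim about the alphabet reduction
and the integrality gaps of~\cite{BGHMRS}.
\end{remark}

\section{Our techniques}

The vertices of the short code graph are the degree $d$ polynomials on
$\F_2^b$, and a step adds the indicator of a random affine subspace of
codimension $d$. Each of the $2^b$ points $x$ gives an eigenfunction
$g\mapsto(-1)^{g(x)}$ with eigenvalue close to $1$. The inefficiency is that
the space of polynomials has dimension about $b^d$. We keep all the points,
but use a space of polynomials of dimension only $b^{1+o(1)}$.

\paragraph{Concatenation.}
Let $q=2^s$. We identify the points with the words of an outer code
$T\subseteq\F_q^{q}$, and allow only sums of polynomials that each depend on a
single symbol $x(z)\in\F_q\cong\F_2^s$. A step of the new graph picks a random
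position $z$ and makes a short code step on that symbol. The vertex space has
dimension at most $qs^d$, which is nearly linear in $b$ if $T$ has dimension
$q^{1-o(1)}$.

For a typical outer code this fails. The polynomials used at different
positions are then essentially independent. Fixing the polynomial at one
position gives a small set that the walk leaves only when it picks that
position. To avoid such sets, every nontrivial character has to be visible at
most positions. A Boolean polynomial of degree $d$ in $y\in\F_q$ is a
combination of monomials $y^{2^{i_1}}\cdots y^{2^{i_d}}$. So what we need is
that, for each choice of $i_1,\dots,i_d$, the \emph{twisted products}
\begin{equation}\label{eq:twisted}
z\longmapsto x(z)^{2^{i_1}}\cdots x(z)^{2^{i_d}}\qquad(x\in T)
\end{equation}
span a code of large distance. Such twisted products were used by
Randriambololona~\cite{Ran13}, for $d=2$, to build good binary codes with good
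Schur squares.

\paragraph{The outer code.}
If $T$ is a Reed--Solomon code, then evenly spaced twists force its degree down
to about $q^{1/d}$, and we are back at~\eqref{eq:old}. We use the fact that, as
a function on $\F_q$, the power $(z^j)^{2^r}$ is the monomial whose exponent is
the cyclic rotation of the bits of $j$ by $r$ places. This monomial has low
degree if $j$ has a short run of zeros in the right location. We require such a
run for each $r$ in a set $R\subseteq\Z_s$.

Raising~\eqref{eq:twisted} to the power $2^c$ does not change its zeros, and it
shifts all the twists by $c$. It is therefore enough that every $d$-tuple of
residues can be shifted into $R$. There are such sets of size $O_d(s^{1-1/d})$,
so only $o(s)$ bits of $j$ are constrained and $T$ has dimension $q^{1-o(1)}$.
The closest earlier construction we know is that of Cascudo~\cite{Cas19}, who
restricts the digits of exponents in cyclic windows to obtain cyclic codes whose
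squares have large distance.

\paragraph{Hypercontractivity.}
As in~\cite{BGHMRS}, we deduce small set expansion from a $(2,4)$-hypercontractive
inequality for the top eigenspace, and we use the Reed--Muller test of
Bhattacharyya et al.~\cite{BKSSZ10}. Here that test tells us only that a character
with a large eigenvalue looks, at most positions $z$, like a set of at most $k$
elements of $\F_q$. We do not try to glue these sets into $k$ codewords of $T$.
Instead we run the classical BCH decoding argument~\cite{Pet60} over the field
$\F_q(Z)$ of rational functions. It attaches to the character a set of at most $k$
\emph{algebraic functions}. This labeling is injective and preserves relations
among four characters, which lets us import Bonami's inequality from a hypercube
whose coordinates are algebraic functions.

\section{Preliminaries}

Graphs are regular and undirected, and may have loops and parallel edges. We
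use the same letter for a graph and its normalized adjacency operator, and we
count eigenvalues with multiplicity. Norms and inner products of real functions
are taken with respect to the uniform probability measure. Thus a nonempty set $S$
with indicator $f$ has $\Phi(S)=1-\langle f,Gf\rangle/\mu(S)$.

For a Cayley graph over an $\F_2$-vector space, the characters form an
orthonormal eigenbasis. The eigenvalue of a character is its average over the
multiset of generators. We identify finite sets with their indicator vectors
over $\F_2$, so that $+$ denotes symmetric difference. We use the convention $0^0=1$.

\begin{theorem}[Bonami's inequality; see {\cite[Chapter 9]{OD14}}]\label{thm:bonami}
If $F$ is a real multilinear polynomial of degree at most $k$ in finitely many
independent uniform $\pm1$ variables, then $\E F^4\le 9^k(\E F^2)^2$.
\end{theorem}

\begin{fact}\label{fact:vdm}
Let $W$ be a set of at most $M$ elements of a field. If $\sum_{u\in W}u^j=0$ for all
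$0\le j<M$, then $W$ is empty.
\end{fact}
\begin{proof}
By the Vandermonde determinant, the vectors $(1,u,\dots,u^{M-1})$ for $u\in W$ are
linearly independent.
\end{proof}

\paragraph{Reed--Muller codes.}
Let $q=2^s$ and $d<s$, and view $\F_q$ as an $s$-dimensional space over $\F_2$. Let
$\RM(s,d)$ be the space of functions $\F_q\to\F_2$ of degree at most $d$. Our
\emph{inner code} is its dual,
\[
\cI=\RM(s,d)^\perp=\RM(s,s-d-1).
\]
A \emph{flat} is an affine $\F_2$-subspace of $\F_q$ of codimension $d$. There are at
most $(2q)^d$ flats, and their indicators span $\RM(s,d)$. For $\beta\subseteq\F_q$ put
\[
\rho(\beta)=\Pr_{A}\bigl[\,|A\cap\beta|\text{ is odd}\,\bigr],
\]
where $A$ is a uniformly random flat. Let $\dist(\beta,\cI)$ denote the unnormalized
Hamming distance from $\beta$ to $\cI$.

\begin{theorem}[{\cite[Theorem 1]{BKSSZ10}}]\label{thm:bkssz}
There is an absolute constant $\kappa>0$ such that for all $d<s$ and all
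$\beta\subseteq\F_q$,
\[
\rho(\beta)\ge\min\bigl\{2^{-d-1}\dist(\beta,\cI),\ \kappa\bigr\}.
\]
\end{theorem}

This is their bound $\min\{2^D\delta,\kappa\}$ for testing degree $D=s-d-1$ on a random
$(D+1)$-dimensional affine subspace, where $\delta$ is the relative distance to the
code. We may and do assume $\kappa\le1/10$.

A \emph{twisted monomial} is a function $\psi(y)=y^{2^{i_1}}\cdots y^{2^{i_e}}$ on
$\F_q$, where $0\le e\le d$ and $i_1,\dots,i_e\in\Z_s$. Note that $y^j$ is a twisted
monomial for every $0\le j<2^d$.

\begin{fact}\label{fact:moments}
A set $\beta\subseteq\F_q$ lies in $\cI$ if and only if $\sum_{y\in\beta}\psi(y)=0$ for
every twisted monomial $\psi$.
\end{fact}
\begin{proof}
A twisted monomial is a product of at most $d$ maps that are $\F_2$-linear, so each of
its $\F_2$-coordinates belongs to $\RM(s,d)$. This gives one direction. Conversely,
$\RM(s,d)$ is spanned by products of at most $d$ linear forms
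$\Tr(by)=\sum_{i<s}b^{2^i}y^{2^i}$. Each such product expands into an $\F_q$-linear
combination of twisted monomials.
\end{proof}

\section{Codes with Good Twisted Products}\label{sec:outer}

In this section we construct the outer code. From here on we fix integers
$d\ge2$ and $a\ge4d(d+1)$, and set
\begin{equation}\label{eq:params}
s=a^d,\qquad q=2^s,\qquad w=2d+2,\qquad \Delta=q/2^w=q/4^{d+1}.
\end{equation}

\subsection{A small set of shifts}

Write the elements of $\Z_s$ with $d$ digits in base $a$, and let $R\subseteq\Z_s$
consist of those with at least one zero digit. Then $0\in R$ and $|R|\le ds/a$.

\begin{lemma}\label{lem:cover}
For all $i_1,\dots,i_d\in\Z_s$ there is $c\in\Z_s$ such that $c+i_1,\dots,c+i_d\in R$.
\end{lemma}
\begin{proof}
Choose the digits of $c$ one at a time, starting from the least significant.
Modulo $a$, the $l$-th digit of $c+i_l$ is the sum of the $l$-th digit of $c$, the
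$l$-th digit of $i_l$, and a carry that depends only on lower digits. Choose the
$l$-th digit of $c$ so that this sum is zero. Later choices do not affect it.
\end{proof}

\subsection{The outer code}

For $0\le j<q$ and $r\in\Z_s$, let $\rot_r(j)$ be the integer obtained by moving the bit
of $j$ in each position $i$ to position $i+r\bmod s$. Since $z^{2^s}=z$ on $\F_q$,
\begin{equation}\label{eq:rot}
(z^j)^{2^r}=z^{\rot_r(j)}\qquad\text{for all }z\in\F_q .
\end{equation}

\begin{definition}
Let $J=\{0\le j<q:\ \rot_r(j)<\Delta\text{ for all }r\in R\}$. The \emph{outer code}
$T\subseteq\F_q[Z]$ is the $\F_q$-span of the monomials $Z^j$ with $j\in J$.
\end{definition}

Because $0\in R$, every $x\in T$ has degree less than $\Delta$.

\begin{lemma}\label{lem:size}
$\log|T|\ge q\cdot2^{-2d(d+1)s/a}\ge2^{s/2}$.
\end{lemma}
\begin{proof}
The condition $\rot_r(j)<\Delta$ says that $w$ specified bits of $j$ are zero. Hence
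$|J|\ge2^{s-w|R|}$, and $w|R|\le2d(d+1)s/a\le s/2$. Finally, $\log|T|=s|J|\ge|J|$.
\end{proof}

The next lemma is the reason for this choice of $T$.

\begin{lemma}\label{lem:twisted}
Let $\psi$ be a twisted monomial and let $\alpha\subseteq T$. The function
$M(z)=\sum_{x\in\alpha}\psi(x(z))$ either vanishes on all of $\F_q$ or has fewer than
$q/4$ zeros.
\end{lemma}
\begin{proof}
For $x=\sum_{j\in J}b_jZ^j\in T$ and $r\in R$, define
\[
x^{[r]}=\sum_{j\in J}b_j^{2^r}Z^{\rot_r(j)}.
\]
This polynomial has degree less than $\Delta$, and by~\eqref{eq:rot} it satisfies
$x^{[r]}(z)=x(z)^{2^r}$ for all $z\in\F_q$.

Write $\psi(y)=y^{2^{i_1}}\cdots y^{2^{i_e}}$ with $e\le d$. By Lemma~\ref{lem:cover}
there is $c$ with $c+i_l\in R$ for all $l\le e$. Then for all $z\in\F_q$,
\[
M(z)^{2^c}=\sum_{x\in\alpha}\prod_{l=1}^e x^{[c+i_l]}(z).
\]
The right side is a polynomial in $z$ of degree less than $d\Delta\le q/4$, and it has
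the same zeros in $\F_q$ as $M$.
\end{proof}

\section{Small Set Expanders from Concatenated Codes}

We now define the graph and analyze it. Fix $\e\in[2^{-d},1)$ and put
$m=\lfloor\e2^d\rfloor$, so that $\e2^{d-1}\le m\le\e2^d$.

For $z\in\F_q$ and $P\in\RM(s,d)$, define $g_{z,P}\colon T\to\F_2$ by
$g_{z,P}(x)=P(x(z))$. Let $\cD\subseteq\F_2^T$ be the span of all these functions. A
\emph{lazy step} is the following random element of $\cD$: with probability $1/2$ it
is $0$, and otherwise it is $g_{z,\mathbf 1_A}$ for a uniformly random position $z$ and
an independent uniformly random flat $A$. The graph $G=G(d,a,\e)$ is the Cayley graph
on $\cD$ whose generators are the sums of $m$ independent lazy steps. Listing
generators with multiplicity makes $G$ a regular multigraph of degree at most
$(2q)^{(d+1)m}$.

\begin{theorem}\label{thm:graph}
Let $n=|\cD|$ be the number of vertices of $G$.
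\begin{enumerate}
\item $G$ has at least $|T|$ eigenvalues that are at least $1-\e$. Moreover,
\[
\log|T|\ge2^{-4d^2s/a}\log n\qquad\text{and}\qquad s\le2\log\log n .
\]
\item Let $k\ge1$ be an integer with $k+1\le\kappa2^{d+1}$. Every function $f$ in the span
of the eigenfunctions with eigenvalue larger than $e^{-\e(k+1)/12}$ satisfies
$\|f\|_4\le3^{k/2}\|f\|_2$, and every nonempty $S\subseteq\cD$ satisfies
\[
\Phi(S)\ge1-e^{-\e(k+1)/12}-3^k\sqrt{\mu(S)} .
\]
\end{enumerate}
\end{theorem}

We prove the first part in Section~\ref{sec:spectrum} and the second in
Section~\ref{sec:hyper}. Throughout, $k$ is as in the second part. Since
$\kappa\le1/10$, we have $5(k+1)\le2^d$.

\subsection{Eigenfunctions and eigenvalues}\label{sec:spectrum}

Every character of $\cD$ has the form $\chi_\alpha(g)=(-1)^{\sum_{x\in\alpha}g(x)}$ for
some $\alpha\subseteq T$. Two sets define the same character exactly when their sum
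lies in $\cC=\cD^\perp$. The \emph{view} of $\alpha$ at a position $z\in\F_q$ is
\[
\alpha_z=\{y\in\F_q:\ x(z)=y\text{ for an odd number of }x\in\alpha\}.
\]
The map $\alpha\mapsto\alpha_z$ is $\F_2$-linear. For every function $h$ from $\F_q$ to a
field of characteristic two,
\begin{equation}\label{eq:view}
\sum_{x\in\alpha}h(x(z))=\sum_{y\in\alpha_z}h(y).
\end{equation}
Taking $h\in\RM(s,d)$ shows that $\alpha\in\cC$ if and only if $\alpha_z\in\cI$ for every
$z$. The outer code makes this criterion robust.

\begin{lemma}\label{lem:distance}
If $\alpha\notin\cC$, then $\alpha_z\in\cI$ for fewer than $q/4$ positions $z$.
\end{lemma}
\begin{proof}
Choose $z_0$ with $\alpha_{z_0}\notin\cI$. By Fact~\ref{fact:moments}
and~\eqref{eq:view}, there is a twisted monomial $\psi$ such that
$M(z)=\sum_{x\in\alpha}\psi(x(z))$ is nonzero at $z_0$. By the same two statements,
$M(z)=0$ whenever $\alpha_z\in\cI$. Now apply Lemma~\ref{lem:twisted}.
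\end{proof}

Put $\rej(\alpha)=\E_z\rho(\alpha_z)$. By~\eqref{eq:view}, the average of $\chi_\alpha$
over a lazy step is $\frac12+\frac12(1-2\rej(\alpha))=1-\rej(\alpha)$. Hence the
eigenvalue of $\chi_\alpha$ in $G$ is
\begin{equation}\label{eq:eigen}
\lambda_\alpha=(1-\rej(\alpha))^m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:graph}, part 1]
For $x\in T$, every view of $\{x\}$ is a single point, so $\rej(\{x\})=2^{-d}$ and
$\lambda_{\{x\}}\ge1-m2^{-d}\ge1-\e$. If $x\ne x'$, then $x(z)\ne x'(z)$ for some $z$, and
a linear form $P$ separates these two values. Thus $g_{z,P}$ separates
$\chi_{\{x\}}$ from $\chi_{\{x'\}}$, and we have found $|T|$ distinct characters with
eigenvalue at least $1-\e$.

In particular $n\ge|T|$, and Lemma~\ref{lem:size} gives $s\le2\log\log n$. On the other
hand,
\[
\log n=\dim\cD\le q\cdot\dim\RM(s,d)\le qs^d .
\]
Since $d\log s=d^2\log a\le d^2a^{d-1}=d^2s/a$, Lemma~\ref{lem:size} gives
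\[
\frac{\log n}{\log|T|}\le s^d\,2^{2d(d+1)s/a}\le2^{(3d^2+2d)s/a}\le2^{4d^2s/a}.
\qedhere
\]
\end{proof}

We next isolate the characters that can have a large eigenvalue.

\begin{definition}
A position $z$ is \emph{good} for $\alpha$ if $\dist(\alpha_z,\cI)\le k$. The set $\alpha$
is \emph{light} if at least $2q/3$ positions are good for it.
\end{definition}

Adding an element of $\cC$ to $\alpha$ does not change the good positions, so we may
speak of light characters.

\begin{lemma}\label{lem:heavy}
If $\alpha$ is not light, then $\lambda_\alpha\le e^{-\e(k+1)/12}$.
\end{lemma}
\begin{proof}
More than a third of the positions have $\dist(\alpha_z,\cI)\ge k+1$. At each of them,
Theorem~\ref{thm:bkssz} and the assumption $k+1\le\kappa2^{d+1}$ give
$\rho(\alpha_z)\ge(k+1)2^{-d-1}$. Thus $\rej(\alpha)\ge(k+1)2^{-d}/6$. The claim follows
from~\eqref{eq:eigen} and $m\ge\e2^{d-1}$.
\end{proof}

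\subsection{Labeling light characters by algebraic functions}

For $\alpha\subseteq T$ and $0\le j<5k$, define the power sum
\[
p_j(\alpha)=\sum_{x\in\alpha}x^j\in\F_q[Z].
\]
It is additive in $\alpha$ and has degree less than $2^d\Delta$. Since $j<2^d$, the
function $y^j$ is a twisted monomial, so Fact~\ref{fact:moments}
and~\eqref{eq:view} give
\begin{equation}\label{eq:local}
\alpha_z+\beta\in\cI\quad\Longrightarrow\quad
p_j(\alpha)(z)=\sum_{y\in\beta}y^j\quad\text{for }0\le j<5k .
\end{equation}
If $\alpha\in\cC$, we may take $\beta=\emptyset$ at every $z$. As $2^d\Delta<q$, this shows
that
\begin{equation}\label{eq:vanish}
\alpha\in\cC\quad\Longrightarrow\quad p_j(\alpha)=0\text{ in }\F_q[Z]
\quad\text{for }0\le j<5k .
\end{equation}

We need a linear-algebraic test for being the power sums of a small set. The
following is a form of the key equation of BCH decoding. Let $F$ be a field of
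characteristic two and let $p=(p_0,\dots,p_{5k-1})\in F^{5k}$. Put
$Q(X)=\sum_{j<5k}p_jX^{-j-1}$. Consider the linear map that sends a polynomial
$\sigma\in F[X]$ of degree at most $k$ to the coefficients of
$X^{-4k},\dots,X^{k-1}$ in $\sigma'-\sigma Q$. Let $B(p)$ be its matrix in the monomial
basis. It has $k+1$ columns, and each entry is $0$, $1$, $p_j$ or $1+p_j$ for some $j$,
in a pattern that does not depend on $F$ or $p$.

\begin{lemma}\label{lem:key}
\leavevmode
\begin{enumerate}
\item If $\beta\subseteq F$ has at most $k$ elements and $p_j=\sum_{y\in\beta}y^j$ for
$0\le j<5k$, then $B(p)$ has a nonzero kernel.
\item If $B(p)$ has a nonzero kernel, then there is a set $U$ of at most $k$ elements of
the algebraic closure of $F$ such that $p_j=\sum_{u\in U}u^j$ for $0\le j<4k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work with Laurent series in $1/X$. If $\sigma\neq0$ has roots $u_1,\dots,u_e$, listed
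with multiplicity, then
\begin{equation}\label{eq:logder}
\frac{\sigma'}{\sigma}=\sum_{i=1}^e\frac1{X-u_i}
=\sum_{j\ge0}\Bigl(\sum_{i=1}^eu_i^j\Bigr)X^{-j-1}.
\end{equation}
For the first part take $\sigma=\prod_{y\in\beta}(X-y)$. By~\eqref{eq:logder}, all
exponents in $\sigma'/\sigma-Q$ are at most $-5k-1$. Multiplying by $\sigma$, all exponents
in $\sigma'-\sigma Q$ are at most $-4k-1$. So $\sigma$ is in the kernel.

For the second part let $\sigma\ne0$ be in the kernel. No exponent above $k-1$ can occur
in $\sigma'-\sigma Q$, so all its exponents are at most $-4k-1$. Dividing by a nonzero
polynomial does not raise the leading exponent, so the same holds for
$\sigma'/\sigma-Q$. By~\eqref{eq:logder}, $p_j=\sum_iu_i^j$ for $0\le j<4k$. Let $U$ be
the set of roots of odd multiplicity.
\end{proof}

Let $\K$ be an algebraic closure of $\F_q(Z)$.

\begin{lemma}\label{lem:lift}
For every light $\alpha$ there is a unique set $U(\alpha)\subseteq\K$ of size at most $k$
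such that
\[
p_j(\alpha)=\sum_{u\in U(\alpha)}u^j\qquad\text{for }0\le j<4k .
\]
\end{lemma}
\begin{proof}
Consider the matrix $B=B(p_0(\alpha),\dots,p_{5k-1}(\alpha))$ over $\F_q[Z]$. Each of its
$(k+1)\times(k+1)$ minors has degree less than $(k+1)2^d\Delta\le4^d\Delta=q/4$.

If $z$ is good, there is $\beta\subseteq\F_q$ with $|\beta|\le k$ and
$\alpha_z+\beta\in\cI$. By~\eqref{eq:local} and the first part of Lemma~\ref{lem:key},
substituting $Z=z$ in $B$ gives a matrix with a nonzero kernel. So all these minors
vanish at $z$. There are at least $2q/3$ good positions, and therefore the minors are
zero as polynomials.

It follows that $B$ has a nonzero kernel over $\F_q(Z)$, and the second part of
Lemma~\ref{lem:key} supplies $U(\alpha)$. For uniqueness, apply Fact~\ref{fact:vdm} to
the symmetric difference of two candidates.
\end{proof}

\begin{lemma}\label{lem:label}
Let $\alpha,\alpha',\alpha_1,\dots,\alpha_4\subseteq T$ be light.
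\begin{enumerate}
\item $U(\alpha)=U(\alpha')$ if and only if $\chi_\alpha=\chi_{\alpha'}$.
\item If $\chi_{\alpha_1}\chi_{\alpha_2}\chi_{\alpha_3}\chi_{\alpha_4}=1$, then
$U(\alpha_1)+U(\alpha_2)+U(\alpha_3)+U(\alpha_4)=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\chi_\alpha=\chi_{\alpha'}$, then $\alpha$ and $\alpha'$ have the same power sums
by~\eqref{eq:vanish}, and so $U(\alpha)=U(\alpha')$.

Conversely, suppose $U(\alpha)=U(\alpha')$, so that $p_j(\alpha)=p_j(\alpha')$ for $j<4k$.
At least $q/3$ positions are good for both sets. At such a position $z$, choose
$\beta,\beta'$ of size at most $k$ with $\alpha_z+\beta\in\cI$ and
$\alpha'_z+\beta'\in\cI$. By~\eqref{eq:local}, the first $4k$ power sums of
$\beta+\beta'$ vanish, and Fact~\ref{fact:vdm} gives $\beta=\beta'$. Thus
$(\alpha+\alpha')_z\in\cI$ for at least $q/3$ positions. By Lemma~\ref{lem:distance},
$\alpha+\alpha'\in\cC$.

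For the second part, we have $\alpha_1+\dots+\alpha_4\in\cC$. By~\eqref{eq:vanish}, the
first $4k$ power sums of $U(\alpha_1)+\dots+U(\alpha_4)$ vanish. This set has at most $4k$
elements, so it is empty by Fact~\ref{fact:vdm}.
\end{proof}

\subsection{Hypercontractivity and expansion}\label{sec:hyper}

Let $L$ be the set of light characters. By Lemma~\ref{lem:label}, $\chi\mapsto U(\chi)$ is
well defined and injective on $L$.

\begin{lemma}\label{lem:hyper}
Every $f$ in the real span of $L$ satisfies $\|f\|_4\le3^{k/2}\|f\|_2$.
\end{lemma}
\begin{proof}
Write $f=\sum_{\chi\in L}c_\chi\chi$. Introduce an independent uniform sign $\xi_u$ for each
$u$ in the finite set $\bigcup_{\chi\in L}U(\chi)$, and let
\[
F=\sum_{\chi\in L}|c_\chi|\prod_{u\in U(\chi)}\xi_u .
\]
This is a multilinear polynomial of degree at most $k$. Its monomials are distinct, so
$\E F^2=\sum_\chi c_\chi^2=\E f^2$. By the second part of Lemma~\ref{lem:label},
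\[
\E f^4=\sum_{\chi_1\chi_2\chi_3\chi_4=1}\ \prod_{i=1}^4c_{\chi_i}
\le\sum_{U(\chi_1)+\dots+U(\chi_4)=\emptyset}\ \prod_{i=1}^4|c_{\chi_i}|=\E F^4,
\]
where both sums range over quadruples in $L$. Theorem~\ref{thm:bonami} now gives
$\E f^4\le9^k(\E f^2)^2$.
\end{proof}

The passage from this inequality to expansion is the argument
of~\cite[Section 4.1]{BGHMRS}, which we include for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:graph}, part 2]
By Lemma~\ref{lem:heavy}, every character with eigenvalue larger than $e^{-\e(k+1)/12}$ is
light. The norm bound therefore follows from Lemma~\ref{lem:hyper}.

Let $f$ be the indicator of $S$, let $\mu=\mu(S)$, and let $f_L$ be the orthogonal
projection of $f$ onto the span of $L$. By H\"older's inequality and
Lemma~\ref{lem:hyper},
\[
\|f_L\|_2^2=\langle f_L,f\rangle\le\|f_L\|_4\,\mu^{3/4}\le3^{k/2}\|f_L\|_2\,\mu^{3/4},
\]
and so $\|f_L\|_2^2\le3^k\mu^{3/2}$. Bound the eigenvalues of light characters by $1$, and
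the others by Lemma~\ref{lem:heavy}. This gives
\[
\langle f,Gf\rangle\le3^k\mu^{3/2}+e^{-\e(k+1)/12}\mu .
\]
Dividing by $\mu$ completes the proof.
\end{proof}

\subsection{Choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{ithm:main}]
Let $k=\lceil(12/\e)\ln(2/\eta)\rceil$, and let $d$ be the least integer with
$k+1\le\kappa2^{d+1}$. Then $d=\log(1/\e)+\log\log(1/\eta)+O(1)$. Also
$2^d\ge5(k+1)\ge1/\e$, so $d\ge2$ and $\e\ge2^{-d}$. Our family consists of the graphs
$G(d,a,\e)$ for all $a\ge4d(d+1)$. It is infinite because $\log n\ge2^{s/2}$.

Put $\mu_0=\eta^2/(4\cdot9^k)=\eta^{O(1/\e)}$. By Theorem~\ref{thm:graph}, every $S$ with
$\mu(S)\le\mu_0$ has $\Phi(S)\ge1-\eta/2-\eta/2$. Next,
\[
s/a=s^{1-1/d}\le2(\log\log n)^{1-1/d},
\]
so the first part of the same theorem gives the stated number of eigenvalues. Finally,
$q=2^s\le(\log n)^2$, so the degree is at most $(2q)^{(d+1)2^d}=(\log n)^{O_d(1)}$.
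\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:perfect}]
Take the graphs $G(d,d^3,\e)$ for $d\ge\max\{5,\log(1/\e)\}$. By
Theorem~\ref{thm:graph}, the number $N$ of eigenvalues that are at least $1-\e$ satisfies
\[
\log N\ge2^{-4s/d}\log n\ge(\log n)^{1-8/d},
\]
and $d\to\infty$ along the family. Given sets $S_d$ of volume $\mu_d\to0$, apply the second
part of the theorem with
\[
k=\min\bigl\{\lfloor\kappa2^{d+1}\rfloor-1,\ \lfloor\tfrac14\log_3(1/\mu_d)\rfloor\bigr\}.
\]
Then $k\to\infty$ and $3^k\sqrt{\mu_d}\le\mu_d^{1/4}\to0$, so $\Phi(S_d)\to1$.
\end{proof}

As observed in~\cite[Remark 4.15]{BGHMRS}, a Cayley graph of this kind yields a code that
needs long lists to correct a few errors, but only short lists to correct almost any
fraction of erasures.

\begin{corollary}[Coding application]\label{cor:codes}
For all $\e,\eta\in(0,1/2)$ there are a constant $h$ and an infinite family of binary linear
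codes of dimension $H$ and length $H^{O_{\e,\eta}(1)}$ with two properties. There are
$2^{H^{1-o(1)}}$ codewords of relative weight at most $\e$, and the support of every subcode
of dimension at least $h$ contains at least a $1-\eta$ fraction of the coordinates.
\end{corollary}
\begin{proof}
Take a graph from Theorem~\ref{ithm:main}, and encode each linear functional on $\cD$ by its
values on the list of generators. The generators span $\cD$, so the code has dimension
$H=\log n$. A character with eigenvalue $\lambda$ gives a word of relative weight
$(1-\lambda)/2$. The common kernel of an $h'$-dimensional space of functionals has volume
$2^{-h'}$, and its expansion equals the relative support of the corresponding subcode. So
$h=\lceil\log(1/\mu_0)\rceil$ suffices.
\end{proof}

\begin{remark}
The gap between Theorem~\ref{ithm:main} and a polynomial number of eigenvalues comes mainly
from the size of $R$, and a better choice of $R$ cannot close it. If $R$ satisfies
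Lemma~\ref{lem:cover}, then each of the $s^d$ tuples in $\Z_s^d$ is one of the $s$ shifts of
a tuple in $R^d$. Hence $|R|\ge s^{1-1/d}$.
\end{remark}

\end{document}
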